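\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\SP}{\mathcal S}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Isomonodromy equations and the Whitham connection\\ on arbitrary spectral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Whitham connection is extended continuously to the space of all spectral curves, including singular and non-reduced ones. Isomonodromic deformations of polystable $\e$-connections are considered in any rank and genus, with regular and irregular singularities. It is proved that for arbitrary bounded initial data the spectral curves converge along subsequences, together with their derivatives, to horizontal sections of the extended connection. An example shows that the initial spectral curve does not determine the limit.
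\end{abstract}

\section{Introduction}

This paper has two aims. The first is to define the Whitham equations of an isomonodromic system on all spectral curves, whatever their singularities and multiplicities. The second is to prove that these equations govern the limit of the solutions, for any initial curve and through any later degeneration.

The description of isomonodromic deformations as modulated algebro-geometric solutions goes back to Boutroux \cite{Bou} and Garnier \cite{Gar}. Takasaki \cite{Tak} related it to Whitham theory. Krichever \cite{K} constructed the isomonodromy equations
\begin{equation}\label{lax}
\p_{t_a}L-\e\, dM_a+[L,M_a]=0,\qquad t_a=\e^{-1}T_a,
\end{equation}
for $\e$-connections with irregular singularities on curves of any genus. At $\e=0$ they become Hitchin flows. His Theorem 7.1 assumes an asymptotic series whose leading term is an abelian function on the Jacobian of a smooth spectral curve $\det(k-L)=0$, and whose first correction is bounded. It derives, as a necessary condition, Whitham equations with the integrals
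\begin{equation}\label{per}
\re\oint k .
\end{equation}
These integrals define a flat real connection on the space of smooth spectral curves, and he asked for a geometric interpretation of it.

For rational systems, Kapaev \cite{Kap} derived the conservation of (\ref{per}) by the WKB method, again for non-singular curves. He pointed out that beyond the discriminant its validity depends on finer properties of the monodromy data. Particular degenerations have been studied on the side of the curves. Bertola \cite{Ber} continued hyperelliptic Boutroux curves through collisions of branch points. Limits of real normalized differentials on stable curves were described in \cite{GK,GKN}. We know of no earlier result that gives the limit equation for solutions whose spectral curves degenerate in an arbitrary way.

In Section 2 a spectral curve is recorded by the power sums $u=(p_1,\dots,p_r)$ of its roots. A variation of the base curve with Beltrami differential $\mu$ determines a unique square integrable form $\kappa$ on the normalization of the reduced spectral curve such that
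\begin{equation}\label{kap0}
d\kappa=0,\qquad \kappa^{0,1}=\mu k,\qquad \re\kappa\ \text{is exact}.
\end{equation}
The Whitham equations are
\begin{equation}\label{wh0}
\dot p_n=n\sum_{j=1}^r k_j^{\,n-1}\kappa_j ,\qquad n=1,\dots,r.
\end{equation}
On smooth curves they are those of \cite{K}. We prove that their right hand side is continuous on the whole space of spectral curves, although the genus, the number of components and the multiplicities all jump.

The characteristic polynomial of an $\e$-connection depends on the gauge. In Section 3 we fix the gauge by a harmonic metric, taken from the twistor family of Deligne and Simpson. Its existence is a theorem of Mochizuki \cite{Mo3}. The twistor parameter is chosen so that the Lax matrix solves Hitchin's equations at a scale $R$ with
\[
1\ll R\ll \e^{-1/2}.
\]
The second inequality ensures that the characteristic polynomial is close to the one computed in any bounded gauge, in particular in the gauge of \cite{K}.

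In Section 4 we differentiate the harmonic gauge along an isomonodromic deformation. The fast Hitchin motion enters the derivative of $L$ as a commutator and drops out of the traces. What remains satisfies a non-abelian form of (\ref{kap0}), with an $L^2$ identity that is uniform in all parameters. For ordinary harmonic metrics on closed surfaces this linearization is known from the study of the energy on Teichm\"uller space \cite{Tol,Tos,HSZ,CTW}. We need it with poles and for small twistor parameter.

Section 5 contains the main result, Theorem \ref{main}. {\it For any family of polystable solutions with bounded initial data, the spectral curves stay bounded and satisfy (\ref{wh0}) up to an error that tends to zero uniformly. Along a subsequence they converge to a $C^1$ solution of (\ref{wh0}) on any given ball in the deformation space.} No ansatz is used and no averaging is needed. The proof shows that the Whitham connection is the uniform limit, as $R\to\infty$, of the isomonodromy connection on harmonic bundles, projected to the Hitchin base. This gives an answer to Krichever's question. The local estimates follow the ideas of Simpson \cite{Sim} and the asymptotic decoupling of Mochizuki \cite{Mo2}, in a weak form that allows multiple eigenvalues.

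The theorem concerns the spectral curve and does not describe the fast phase. We do not estimate the rate of convergence. The passage to a subsequence is unavoidable, as an example from the second Painlev\'e equation shows.

\section{Spectral curves}

Let $B$ be a closed ball, of any size, that parametrizes a smooth family of curves $\Gamma_T$ with punctures $P_m$ and with $(d_m-1)$-jets of local coordinates at them. These are the deformation parameters of \cite{K}. Put $D=\sum d_mP_m$. The case $D=0$ is allowed.

Choose representatives $w_m$ of the jets smoothly in $T$, and trivialize the family by a connection that preserves them. We obtain one surface $S$ with complex structures $J_T$. These do not depend on $T$ in disjoint discs $U_m\ni P_m$, where $w_m$ is a holomorphic coordinate. Put
\[
S^0=S\setminus\{P_m\},\qquad K_0=S\setminus\textstyle\bigcup U_m .
\]
A tangent vector $X$ to $B$ defines a Beltrami differential $\mu$ supported in $K_0$. It is characterized by $(\p_X\phi)^{0,1}=\mu\phi$ for every family $\phi$ of $(1,0)$-forms. Thus the irregular times are treated in the same way as the moduli of the curve. Norms of tensors refer to a fixed metric on $S$, and $\|\cdot\|$ is the $L^2$ norm for one-forms.

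A {\it spectral curve} over $T$ is any point
\[
u=(p_1,\dots,p_r)\in\SP_T=\bigoplus_{n=1}^rH^0\big(\Gamma_T,K^n(nD)\big).
\]
Its roots $k_1,\dots,k_r$ are defined by $\sum_jk_j^n=p_n$. The spaces $\SP_T$ form a vector bundle $\SP\to B$. We fix smooth trivializations of its summands, with Euclidean norms, and put
\[
N(u)=1+\sum_n|p_n|^{1/n}.
\]
On a compact set $K\subset S^0$ the roots are bounded by $C_KN(u)$.

We regard $p_n$ as a symmetric tensor on $S^0$. A tangent vector to $\SP$ over $X$ is then a collection of tensors $\dot p_n$. An element of $\SP_T$ is determined by its restriction to any disc. Hence a sequence of tangent vectors converges if the base points and the vectors $X$ converge, and the tensors converge weakly on one disc.

Let $Z=Z(u)$ be the finite set consisting of the punctures and the points where the number of distinct roots drops. Over $S\setminus Z$ the distinct roots form an unramified covering $\Sigma^0$. It carries the tautological differential $k$ and a locally constant multiplicity $e\geq1$. Its compactification $\Sigma$, which may be disconnected, is the normalization of the reduced spectral curve.

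For any finite set there are cut-off functions $\chi$ that vanish near it, tend to $1$, and satisfy $\|d\chi\|\to0$. Hence an $L^2$ form that is closed off a finite set is closed. If its real part is exact off that set, then it is exact.

\begin{lem}\label{kappa}
There is a unique $\kappa\in L^2(\Sigma^0)$ satisfying (\ref{kap0}) on $\Sigma^0$. Moreover, $\|\kappa^{1,0}\|=\|\mu k\|$.
\end{lem}
\pf The form $\mu k$ is square integrable, since $\mu$ vanishes near the punctures. Let $f\in W^{1,2}(\Sigma)$ be a real solution of $d(*df+2\im\mu k)=0$, and put
\[
\kappa=2\p f+\mu k-\overline{\mu k}.
\]
Then $\re\kappa=df$, and $\im\kappa=*df+2\im\mu k$ is closed. Stokes' formula gives $\int\kappa\wedge\bar\kappa=0$, which is the equality of norms. The difference of two solutions is a holomorphic $L^2$ differential on $\Sigma^0$. It extends to $\Sigma$ and has imaginary periods, so it vanishes. \qed

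A closed form is exact if and only if it pairs to zero with all closed compactly supported forms. Therefore conditions (\ref{kap0}) pass to weak limits.

Define symmetric tensors on $S\setminus Z$ by
\begin{equation}\label{W}
W_n(u,X)=n\sum_x e(x)\,k(x)^{n-1}\kappa(x),
\end{equation}
where $x$ runs over the fiber of $\Sigma^0$.

\begin{lem}
The collection $W(u,X)=(W_n)$ is a tangent vector to $\SP$ at $u$ over $X$.
\end{lem}
\pf The derivative of a smooth family of holomorphic $n$-differentials through $p\,dz^n$ has the form
\begin{equation}\label{tang}
q\,dz^n+n\mu p\,dz^{n-1}d\bar z,\qquad \p_{\bar z}q=\mu\,\p_zp+np\,\p_z\mu .
\end{equation}
Write $k=y\,dz$ and $\kappa=\eta\,dz+\mu y\,d\bar z$. Closedness means $\p_{\bar z}\eta=\p_z(\mu y)$. So $W_n$ has the form (\ref{tang}) off $Z$, with $q=n\sum e\,y^{n-1}\eta$.

Subtract the derivative of any smooth section of $\SP$ through $u$. The difference is a holomorphic $n$-differential off $Z$. It is locally square integrable on $S^0$, hence holomorphic there. Near $P_m$ we have $y=O(w_m^{-d_m})$ and $\eta\in L^2$, so the pole has order at most $nd_m$. \qed

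Since $W$ is linear in $X$, it is a connection on $\SP\to B$. A $C^1$ section is called {\it horizontal} if
\begin{equation}\label{wh}
\p_Xu=W(u,X)\quad\text{for all }X.
\end{equation}
For smooth curves with fixed singular parts of the roots, the derivative of $k$ at a fixed point of $S$ is a closed $L^2$ form with $(0,1)$-part $\mu k$. In that case (\ref{wh}) says that the periods (\ref{per}) are constant. Thus $W$ extends the connection of \cite[Corollary 7.1]{K}.

\begin{thm}\label{cont}
The connection $W$ is continuous on the whole of $\SP$.
\end{thm}
\pf Let $u_\nu\to u$ and $X_\nu\to X$, with varying base points. The norms $\|\kappa_\nu\|$ are bounded by Lemma \ref{kappa}. Let $\Omega$ be open and relatively compact in $S\setminus Z(u)$. For large $\nu$, each root $x'$ of $u_\nu$ over $\Omega$ is close to a unique root $x$ of $u$. We write $x'\to x$. Then $\sum_{x'\to x}e(x')=e(x)$. On the part of $\Sigma^0$ over $\Omega$, put
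\[
\alpha_\nu(x)=\frac1{e(x)}\sum_{x'\to x}e(x')\,\kappa_\nu(x').
\]
The $L^2$ norms of these forms are bounded independently of $\nu$ and $\Omega$. Off the finite set over $Z(u_\nu)$, the form $\alpha_\nu$ is a weighted trace under an unramified covering. So it is closed and has exact real part there, and hence everywhere over $\Omega$. Its $(0,1)$-part for the structure $J_{T_\nu}$ tends to $\mu k$ uniformly.

Exhaust $S\setminus Z(u)$ by the sets $\Omega$. Every weak limit of $\alpha_\nu$ lies in $L^2(\Sigma^0)$ and satisfies (\ref{kap0}), so it equals $\kappa$. Finally, $k_\nu(x')-k(x)\to0$ uniformly over $\Omega$. Therefore
\[
W_n(u_\nu,X_\nu)-n\sum_xe(x)k(x)^{n-1}\alpha_\nu(x)\to0\quad\text{in }L^2(\Omega).
\]
Hence $W_n(u_\nu,X_\nu)\to W_n(u,X)$ weakly on $\Omega$. \qed

\section{Harmonic gauge}

Let $E$ be a holomorphic bundle of rank $r$ and degree $0$ on $\Gamma_T$. Let $\nabla$ be a meromorphic connection on $E$ with poles bounded by $D$, regarded as a flat connection on $S^0$. As in \cite{K}, we assume that the leading coefficient at a multiple pole has distinct eigenvalues. The corresponding $\e$-connection is $\e\nabla$, with $\e>0$.

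The connection is {\it stable} if all proper nonzero invariant subbundles have negative degree. It is {\it polystable} if it is a direct sum of stable connections of degree zero. Irreducible connections, in particular those with generic exponents, are stable.

In our trivialization the isomonodromic deformation has a simple form. The smooth bundle, the flat connection on $S^0$ and the holomorphic frames over $U_m$ stay fixed. The holomorphic structure at $T$ is the $(0,1)$-part of $\nabla$ for $J_T$. This preserves the monodromy, the Stokes matrices and the exponents in the coordinates $w_m$, so it is the deformation described by (\ref{lax}). It also preserves invariant subbundles and their degrees.

A Hermitian metric $h$ on $E|_{S^0}$ is called {\it moderate} if its Gram matrix $H$ in a holomorphic frame at each $P_m$ satisfies $|H|+|H^{-1}|=O(|w_m|^{-\delta})$ for all $\delta>0$. Let $\pb+\p_h$ be its Chern connection and $F_h$ the curvature. Write
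\[
\nabla=\pb+\p_h+\theta,\qquad L=\e\theta .
\]
We call $L$ the Lax matrix in the gauge $h$. Its sign is opposite to that in \cite{K}. This is immaterial, because $W$ commutes with $k\mapsto-k$.

Fix $c\in(0,1/2]$ and put
\begin{equation}\label{defM}
M(h)=F_h+c[\theta,\theta^*],\qquad d_A=\pb+\p_h+c(\theta-\theta^*),\qquad R^2=\frac{c(1-c)}{\e^2}.
\end{equation}
Brackets of forms are graded. The connection $d_A=\p_A+\pb_A$ is unitary. Flatness of $\nabla$ means $F_h+\pb\theta=0$, and therefore
\begin{equation}\label{MdA}
M(h)=-d_A\theta .
\end{equation}
We call $h$ {\it harmonic} if it is moderate and $M(h)=0$. In that case (\ref{defM}) and (\ref{MdA}) give Hitchin's equations for the Higgs field $RL$:
\begin{equation}\label{hit}
\pb_AL=0,\qquad F_A+R^2[L,L^*]=0 .
\end{equation}
The value $c=1/2$ corresponds to the usual harmonic metric of a flat bundle.

\begin{prop}[Mochizuki]\label{moc}
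A polystable connection has a harmonic metric for every $c\in(0,1/2]$. For this metric, $\Tr L^n\in H^0(\Gamma_T,K^n(nD))$.
\end{prop}
This is the case of curves and trivial parabolic weights in \cite[Theorem 1.1]{Mo3}, which gives adapted harmonic metrics on polystable good filtered $\lambda$-flat bundles of degree zero. We apply it to $\pb+\lambda\nabla^{1,0}$, where $c=\lambda^2/(1+\lambda^2)$. The irregular parts of the Higgs field are those of the $\lambda$-connection divided by $1+\lambda^2$ \cite[\S7.4]{Mo1}, which bounds the poles. Adaptedness is the required bound for $H$. The function $\log\det H$ is harmonic, so it equals $b_m\log|w_m|+O(1)$ with $b_m\geq0$. Since $\deg E=0$, all $b_m$ vanish, and the bound for $H^{-1}$ follows.

We use three local formulas. Let $\Delta=\p_z\p_{\bar z}$, and identify two-forms with their coefficients at $dz\wedge d\bar z$. Let $s$ be a flat section of any flat bundle with a metric, and write $\theta=a\,dz$. Then $\pb s=0$ and $\p_hs=-\theta s$. Hence $\p_z|s|^2=-\langle as,s\rangle$ and
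\begin{align}
\Delta|s|^2&=(1-c)|as|^2+c|a^*s|^2-\langle Ms,s\rangle,\label{b1}\\
\Delta\log|s|^2&\geq\frac{(1-c)|(as)^\perp|^2-\langle Ms,s\rangle}{|s|^2}.\label{b2}
\end{align}
Here $\perp$ denotes the component orthogonal to $s$. Both $\theta$ and $M$ act on tensor bundles as derivations. For a harmonic metric and $L=b\,dz$, equations (\ref{hit}) give
\begin{equation}\label{b3}
\Delta|b|^2=|\p_Ab|^2+R^2|[b,b^*]|^2 .
\end{equation}

A subharmonic function on a punctured disc that is bounded above by $o(\log|w|^{-1})$ is bounded above and extends subharmonically. Apply this and (\ref{b2}) to the identity map between two harmonic metrics. Its norm is then constant, and (\ref{b1}) shows that both metrics have the same $\theta$. Thus
\[
u=(\Tr L,\dots,\Tr L^r)\in\SP_T
\]
depends only on $\nabla$, $\e$ and $c$. We call it the {\it harmonic spectral curve}.

By Simpson's estimate (\cite{Sim}, see \cite[\S2]{Mo2}), if the eigenvalues of the Higgs field of a harmonic bundle on a disc are bounded by $\rho$, then its norm on a smaller disc is at most $C(\rho+1)$. The constant depends only on the rank and the discs. Applying this to $RL$, we get
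\begin{equation}\label{simp}
\sup_K|L|\leq C_KN(u)\qquad(R\geq1,\ K\subset S^0\text{ compact}).
\end{equation}

We now compare the harmonic gauge with other gauges. A moderate metric $h^0$ with Lax matrix $L^0$ is called {\it $C_0$-bounded} if
\[
\int_{S^0}\big(|F_{h^0}|+|[L^0,L^{0*}]|\big)+\sup_{K_0}|L^0|\leq C_0 .
\]

\begin{lem}\label{comp}
Let $R\geq1$ and $\e R^2\leq1$, and let $h^0$ be $C_0$-bounded. Then the harmonic spectral curve satisfies
\[
N(u)\leq C,\qquad \|p_n-\Tr(L^0)^n\|_{L^1(K_0)}\leq C\e R^2 .
\]
The constant depends only on $C_0$, $r$ and the family of curves.
\end{lem}
\pf We have $\int|M(h^0)|\leq CR^2$, because $c\e^{-2}\leq2R^2$. For $1\leq l\leq r$, regard the identity as a flat section $s_l$ of $\mathrm{Hom}\big((\Lambda^lE,h^0),(\Lambda^lE,h)\big)$. Put $f=\log|s_l|^2$. By (\ref{b2}),
\[
\Delta f\geq\tfrac12|(\theta s_l)^\perp|^2/|s_l|^2-C|M(h^0)| .
\]
This inequality extends across the punctures as an inequality of measures. Indeed, after adding a local potential of $C|M(h^0)|$, the function $f$ is subharmonic and bounded above by $o(\log|w_m|^{-1})$.

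Integration over $S$ shows that the first term on the right has integral at most $CR^2$, and that the measure $\Delta f$ has total variation at most $CR^2$. The gradient of the Green function is integrable, so $\|df\|_{L^1}\leq CR^2$. The component of $\theta s_l$ along $s_l$ is $-(\p f)s_l$. Hence
\begin{equation}\label{xi}
\|\xi\|_{L^1(S)}\leq CR^2,\qquad\text{where }\ \xi=\sum_l|\theta s_l|/|s_l| .
\end{equation}

At a point of $K_0$ choose a basis that is orthonormal for $h^0$ and orthogonal for $h$, with $h$-lengths $\rho_1\geq\dots\geq\rho_r$. Let $Y=\theta_h-\theta_{h^0}$. Then $\theta s_l$ is the derivation $Y^{(l)}$ of $\Lambda^lE$ induced by $Y$. For multi-indices $I,I'$ of length $l$, the definition of $\xi$ gives
\[
|Y^{(l)}_{II'}|\prod_{i\in I}\rho_i\leq C\xi\,\rho_1\cdots\rho_l .
\]
Take first $I=\{1,\dots,l\}$. The choices $I'=I$ and $I'=\{1,\dots,l-1,j\}$ give $|Y_{ij}|\leq C\xi$ for $i\leq j$. Next take $I'=\{1,\dots,l\}$ and $I=\{1,\dots,l-1,i\}$. This gives $|Y_{ij}|\rho_i/\rho_j\leq C\xi$ for $i>j$.

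So $Y=Y^++Y^-$, with $|Y^+|_{h^0}\leq C\xi$ and $|Y^-|_h\leq C\xi$, and
\[
L-\e Y^-=L^0+\e Y^+ .
\]
Take traces of powers. Estimate the left side in the metric $h$ by (\ref{simp}), and the right side in $h^0$. Where $\e\xi\leq N=N(u)$, we obtain
\[
|p_n-\Tr(L^0)^n|\leq C\e\xi N^{n-1}.
\]
Where $\e\xi>N$ this holds as well, since the left side is at most $CN^n$. Integrate over $K_0$ and use (\ref{xi}). All norms on $\SP_T$ are equivalent, so $|p_n|\leq C+CN^{n-1}$ for every $n$. This bounds $N$, and the lemma follows. \qed

In \cite[\S\S2,\,7]{K} an $\e$-connection is given by a matrix differential $L$ with poles at $D\neq0$ and with $rg$ apparent simple poles $\gamma_s$. Near $\gamma_s$ the system becomes holomorphic in the frame
\[
\Phi_s=G_s\,\mathrm{diag}(z-z(\gamma_s),1,\dots,1),
\]
where the constant matrix $G_s$ depends continuously on the Tyurin parameters. These frames define a bundle of degree $-rg$. We take for $E$ its tensor product with $\mathcal O(gP_1)$.

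We say that a sequence of such matrices {\it converges} if its parameters converge, the limit points $\gamma_s$ are distinct from each other and from the punctures, and the leading coefficients of the limit have distinct eigenvalues at every puncture.

\begin{lem}\label{tyu}
The terms of a convergent sequence, from some point on, have $C_0$-bounded metrics with a common constant $C_0$. These can be chosen so that $L^0=L$ on a fixed disc in $K_0$.
\end{lem}
\pf Near $P_m$ a polynomial gauge transformation makes the off-diagonal entries $O(w_m^{d_m-1})dw_m$. In the usual recursion for it one divides only by differences of the leading eigenvalues, so it converges together with $L$. The twist at $P_1$ adds only a scalar to $L$.

Declare these frames orthonormal near $P_m$, the frames $\Phi_s$ orthonormal near $\gamma_s$, and the standard frame orthonormal elsewhere. Interpolate in small fixed annuli. The curvature is uniformly bounded, and $L^0$ is uniformly bounded away from the punctures. Near $P_m$ we have $[L^0,L^{0*}]=O(|w_m|^{-1})$, which is integrable. \qed

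\section{Variation of the harmonic gauge}

In this section $\e$, $c$ and the connection are fixed. We assume that the connection is stable. In the polystable case the constructions are applied to each summand and the results are added.

Let $T(t)$ be a smooth path with tangent vector $X$ at $t=0$. Let $h_t$ be harmonic metrics along it. Put $h=h_0$ and $h_t=h(s\,\cdot,\cdot)$. The symbols $\theta^t$, $M^t$, $\p_h$, $\pb$ refer to the fixed metric $h$ and the structure $J_{T(t)}$. The form $M^t$ is smooth in $t$, is supported in $K_0$, and vanishes at $t=0$. The field of $h_t$ is $\theta^t+Y$, and its $h_t$-adjoint is $\theta^{t*}+Y'$, where
\begin{equation}\label{YY}
Y=-s^{-1}\p_hs,\qquad Y'=s^{-1}\big([\theta^{t*},s]-\pb s\big).
\end{equation}

\begin{lem}\label{lip}
The metrics $h_t$ can be scaled so that, for small $t$,
\[
\sup_{S^0}|s-1|+\|\nabla s\|\leq C|t| .
\]
Here the constant may depend on the connection and on $c$.
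\end{lem}
\pf Apply (\ref{b1}) to the identity map from $(E,h)$ to $(E,h_t)$ and to its inverse. Since $s$ is Hermitian, $|\pb s|=|\p_hs|$ and $|[\theta^{t*},s]|=|[\theta^t,s]|$. So (\ref{YY}) gives, for some $c_1>0$,
\begin{equation}\label{sub}
\Delta\Tr s\geq c_1\frac{|\nabla s|^2}{\Tr s}+\Tr(M^ts),\qquad \Delta\Tr s^{-1}\geq-\Tr(M^ts^{-1}).
\end{equation}
Near the punctures $\log\Tr s^{\pm1}$ is subharmonic by (\ref{b2}). The metrics are moderate, so $s^{\pm1}$ is bounded and (\ref{sub}) holds on $S$ in the sense of distributions. Also $\Delta\log\det s=\Tr M^t$. Hence we can scale $h_t$ so that $|\log\det s|\leq C|t|$.

We use two facts.

(a) If $\Delta\phi\geq-\eta$ on $S$ for a constant $\eta$, then $\sup\phi$ exceeds the mean of $\phi$ by at most $C\eta$. This follows from Green's formula.

(b) A uniformly bounded sequence of endomorphisms $g$ with $\|\nabla g\|\to0$ has a subsequence that converges almost everywhere to a constant scalar. Indeed, Rellich's theorem gives a bounded flat limit. It extends holomorphically to the punctures because $h$ is moderate, and it is scalar by stability.

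Put $g=s/\sup\Tr s$. By (\ref{sub}), $\Delta\Tr g\geq c_1|\nabla g|^2-C|t|$. So $\|\nabla g\|\to0$ as $t\to0$, and by (a) the mean of $\Tr g$ tends to $1$. By (b), $g\to1/r$ in measure. Taking determinants, we get $\sup\Tr s\to r$. Since $\det s\to1$ uniformly, it follows that $\delta=\sup|s-1|\to0$.

The function $\phi=\Tr s+\Tr s^{-1}-2r$ is now comparable to $|s-1|^2$. Adding the inequalities (\ref{sub}) gives $\Delta\phi\geq c_2|\nabla s|^2-C|t|\delta$ with $c_2>0$. Hence
\begin{equation}\label{two}
\|\nabla s\|^2\leq C|t|\delta,\qquad \delta^2\leq C\int_S|s-1|^2+C|t|\delta .
\end{equation}
Suppose that $\delta/|t|\to\infty$ along a sequence. Then (b) applies to $(s-1)/\delta$. The trace of this endomorphism is $\delta^{-1}\log\det s+O(\delta)$ and tends to zero. So a subsequence tends to zero almost everywhere, which contradicts the second inequality in (\ref{two}). Thus $\delta\leq C|t|$, and the first inequality completes the proof. \qed

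\begin{lem}\label{var}
The harmonic spectral curve is differentiable along the path. There are a Hermitian endomorphism $v$ and an $\mathrm{End}\,E$-valued one-form $\beta$ on $S^0$ such that
\begin{gather}
\dot p_n=n\Tr(L^{n-1}\beta),\label{v1}\\
\beta^{0,1}=\mu L,\qquad \beta+\beta^*=-d_Av,\qquad d_A\beta=R^2[L,[L^*,v]],\label{v2}\\
\|\beta^{1,0}\|^2+R^2\|[L,v]\|^2=\|\mu L\|^2 .\label{v3}
\end{gather}
\end{lem}
\pf First vary the complex structure with $h$ fixed. The Hermitian part $\frac12(\theta^t+\theta^{t*})$ of $\nabla$ and its unitary part do not depend on $t$. Hence the derivative of $\theta^t$ at $t=0$ is
\[
\sigma=\mu\theta-(\mu\theta)^* ,
\]
and the derivative of $d_A$ is $(2c-1)\sigma$. Now $[\mu\theta,\theta]=0$ because the coefficients commute, and $[(\mu\theta)^*,\theta]=0$ by type. So (\ref{MdA}) gives $\dot M^t=-d_A\sigma$ at $t=0$.

By Lemma \ref{lip}, every sequence $t\to0$ has a subsequence along which $(s-1)/t$ converges weakly in $W^{1,2}_{loc}$ to a bounded Hermitian endomorphism $v_0$ with $\nabla v_0\in L^2(S^0)$. Since $|\pb v_0|=|\p_hv_0|$, both $\p_hv_0$ and $[\theta,v_0]$ lie in $L^2(S^0)$. The equation $M(h_t)=0$ reads
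\[
M^t-\pb Y+c[Y,\theta^{t*}]+c[\theta^t,Y']+c[Y,Y']=0 .
\]
The last term is $O(t^2)$ in $L^1$. Divide by $t$ and pass to the limit:
\[
-d_A\sigma+\pb_A\p_hv_0+c\big[\theta,[\theta^*,v_0]-\pb v_0\big]=0 .
\]
Substitute $\p_h=\p_A-c\theta$ and $\pb=\pb_A+c\theta^*$, and use $\pb_A\theta=0$. We obtain
\begin{equation}\label{lin}
\pb_A\p_Av_0+c(1-c)[\theta,[\theta^*,v_0]]=d_A\sigma .
\end{equation}
This equation is elliptic, so $v_0$ is smooth. Put $v=\e v_0$ and $\beta=\e(\sigma-\p_Av_0)$. Then $\beta\in L^2(S^0)$, and (\ref{v2}) follows from (\ref{lin}) and $\sigma^*=-\sigma$.

Pair the last equation of (\ref{v2}) with $\chi v$, where $\chi$ is a cut-off function at the punctures. The term containing $d\chi$ tends to zero, since $v$ is bounded. Thus
\[
R^2\int\Tr\big(v[L,[L^*,v]]\big)=-\int\Tr(d_Av\wedge\beta)=\int\Tr(\beta^*\wedge\beta).
\]
The coefficients of the two outer integrands are $|[L,v]|^2$ and $|\beta^{0,1}|^2-|\beta^{1,0}|^2$. This proves (\ref{v3}). The same computation for the difference of two limits $v_0$, with $\mu=0$, shows that $\beta$ does not depend on the subsequence.

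Let $L_t$ be the harmonic Lax matrix at time $t$. Then $L_t-L=O(t)$ in $L^2_{loc}$. By (\ref{b3}) the squared norm of $L_t$ is subharmonic, so $L_t$ is locally uniformly bounded. Along our subsequence,
\[
(L_t-L)/t\ \rightharpoonup\ \e(\sigma-\p_hv_0)=\beta+c[\theta,v].
\]
Finally, $\Tr L_t^n-\Tr L^n=n\Tr\big(L^{n-1}(L_t-L)\big)+O(t^2)$ in $L^1_{loc}$. The commutator does not contribute to the trace. So the difference quotients of $p_n$ converge weakly to the right side of (\ref{v1}). Since $\SP$ has finite rank, they converge in $\SP$. \qed

\begin{cor}\label{gron}
For $R\geq1$ the harmonic spectral curves of an isomonodromic family satisfy $N(u(T))\leq CN(u(T_0))$ for all $T,T_0\in B$. The constant depends only on $r$ and the family of curves.
\end{cor}
\pf By (\ref{simp}) and (\ref{v3}), $\|\beta\|\leq CN|X|$. By (\ref{v1}), restricted to $K_0$, the derivative of $p_n$ in the chosen trivialization is at most $CN^n|X|$. Hence $G=1+\sum_n|p_n|^{2r!/n}$ satisfies $|\dot G|\leq CG|X|$. Integrate along the segment from $T_0$ to $T$. \qed

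\section{The Whitham limit}

\begin{thm}\label{unif}
For every compact set $\mathcal K\subset\SP$ and every $\eta>0$ there is $R_0$ with the following property. Take any polystable isomonodromic family and any $\e>0$, $c\in(0,1/2]$ with $R\geq R_0$. Then its harmonic spectral curve satisfies
\[
|\p_Xu-W(u,X)|\leq\eta|X|
\]
at every point $T$ where $u(T)\in\mathcal K$.
\end{thm}
\pf Otherwise there is a sequence of counterexamples with $R_\nu\to\infty$, $u_\nu\to u$ and unit vectors $X_\nu\to X$. In view of Theorem \ref{cont}, it suffices to show that along a subsequence the tensors (\ref{v1}) converge weakly to $W_n(u,X)$ off $Z(u)$. We drop the index $\nu$ from $L$, $\beta$, $v$, $A$ and $R$. The symbols $\Sigma^0$, $k$, $e$, $\kappa$ refer to the limit $u$.

By (\ref{simp}) and (\ref{v3}),
\begin{equation}\label{e1}
\|\beta\|+R\|[L,v]\|\leq C .
\end{equation}
Let $K\subset S\setminus Z(u)$ be compact. Write $L=b\,dz$ in local holomorphic coordinates that converge with $\nu$. The matrices $b$ are bounded near $K$. Integrating (\ref{b3}) against a fixed cut-off function gives
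\begin{equation}\label{e2}
\|d_Ab\|_{L^2(K)}+R\|[b,b^*]\|_{L^2(K)}\leq C_K .
\end{equation}

For $x\in\Sigma^0$ over $K$ and large $\nu$, let
\[
\Pi(x)=\frac1{2\pi i}\oint(y-b)^{-1}dy
\]
be the spectral projector for the $e(x)$ eigenvalues close to $k(x)$. The contour is a small circle, on which the resolvent is uniformly bounded. Hence $\Pi$ is bounded, commutes with $b$, and satisfies
\begin{equation}\label{e3}
\pb_A\Pi=0,\qquad |d_A\Pi|\leq C_K|d_Ab|,\qquad |[\Pi,v]|\leq C_K|[b,v]| .
\end{equation}
Differentiating $\Pi^2=\Pi$ gives
\begin{equation}\label{e4}
d_A\Pi=[\Pi,[\Pi,d_A\Pi]] .
\end{equation}

By (\ref{e2}) we may assume that $[b,b^*]\to0$ almost everywhere. At such a point every limit of the matrices $b$ in unitary frames is normal, and its eigenvalues are the roots of $u$. A normal matrix is diagonalizable and has orthogonal spectral projectors. So dominated convergence gives
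\begin{equation}\label{e5}
\Pi-\Pi^*\to0,\qquad L-\sum_xk(x)\Pi(x)\to0\qquad\text{in }L^2(K).
\end{equation}
This holds whether or not the roots are multiple.

Consider the one-forms
\[
\alpha_\nu=e^{-1}\Tr(\Pi\beta)
\]
on the part of $\Sigma^0$ over $K$. They are bounded in $L^2$. Exhausting $S\setminus Z(u)$ by compact sets and passing to a subsequence, we get a weak limit $\alpha$ on $\Sigma^0$. We check that it satisfies the conditions of Lemma \ref{kappa}.

{\it Square integrability.} By (\ref{e5}), $|\Pi|^2\to e$ boundedly and in measure. So (\ref{e1}) gives $|\int\alpha\wedge\phi|\leq C\|\phi\|$ for all compactly supported forms $\phi$, with $C$ independent of the support. Hence $\alpha\in L^2(\Sigma^0)$.

{\it Type.} By (\ref{v2}), the $(0,1)$-part of $\alpha_\nu$ is $e^{-1}\mu_\nu\Tr(\Pi L)$. It tends to $\mu k$.

{\it Closedness.} By (\ref{v2}) and (\ref{e3}),
\[
d\Tr(\Pi\beta)=\Tr(\p_A\Pi\wedge\mu_\nu L)+R^2\Tr\big(\Pi[L,[L^*,v]]\big).
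\]
Both terms vanish, because $\Pi$ commutes with $L$ and (\ref{e4}) holds.

{\it The real part.} By (\ref{v2}),
\[
2\re\Tr(\Pi\beta)=-d\Tr(\Pi v)+\Tr(v\,d_A\Pi)+\Tr\big((\Pi^*-\Pi)\beta^*\big).
\]
The first term is exact, since $\Tr(\Pi v)$ is a single-valued function on the part of $\Sigma^0$ over $K$. By (\ref{e4}) the second term is bounded by $C_K|[\Pi,v]|\,|d_A\Pi|$. By (\ref{e1})--(\ref{e3}) it is therefore $O(1/R)$ in $L^1$. The third term tends to zero in $L^1$ by (\ref{e1}) and (\ref{e5}). Hence $\re\alpha$ pairs to zero with all closed compactly supported forms, and so is exact.

Thus $\alpha=\kappa$. By (\ref{e1}) and (\ref{e5}),
\[
n\Tr(L^{n-1}\beta)-n\sum_xe(x)k(x)^{n-1}\alpha_\nu(x)\to0\quad\text{in }L^1(K).
\]
The second term converges weakly to $W_n(u,X)$, and the theorem is proved. \qed

From now on we put $c=\e^{3/2}$. Then $R\to\infty$ as $\e\to0$, while $\e R^2\leq\e^{1/2}$.

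\begin{thm}\label{main}
Let $\e\nabla_\e(T)$, $T\in B$, be polystable isomonodromic families, and let $u_\e(T)$ be their harmonic spectral curves. Suppose that at one point $T_0$ they have $C_0$-bounded metrics, with $C_0$ independent of $\e$. Then the following holds as $\e\to0$.

(i) The curves $u_\e(T)$ are uniformly bounded on $B$, and
\[
\sup_{T\in B,\ |X|\leq1}|\p_Xu_\e-W(u_\e,X)|\to0 .
\]

(ii) Every sequence $\e\to0$ has a subsequence along which $u_\e$ converges uniformly on $B$, together with its first derivatives, to a horizontal section $u$ of class $C^1$.

(iii) If $L^0$ is the Lax matrix of $\e\nabla_\e(T)$ in any $C_1$-bounded gauge, at any $T\in B$, then
\[
\|\Tr(L^0)^n-p_n(u_\e(T))\|_{L^1(K_0)}\leq C\e^{1/2},
\]
with $C$ independent of $\e$ and $T$.
\end{thm}
\pf Lemma \ref{comp} gives (iii) and bounds $u_\e(T_0)$. Corollary \ref{gron} then bounds $u_\e$ on $B$, and Theorem \ref{unif} gives (i).

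The connection $W$ is bounded on compact sets, so the sections $u_\e$ are uniformly Lipschitz. Let $u$ be a uniform limit of a subsequence. By (i) and Theorem \ref{cont}, $\p_Xu_\e\to W(u,X)$ uniformly. Integration along segments shows that $u$ has the continuous partial derivatives $W(u,X)$. This proves (ii). \qed

In the variables of \cite{K} the result takes the following form.

\begin{cor}\label{corlax}
Let $L_\e(T)$ be solutions of (\ref{lax}) with polystable connections, for a sequence $\e\to0$. Suppose that $L_\e(T_0)$ converges. Then there are a subsequence and a horizontal section $u$ over $B$ with the following property. Whenever $T_\e\to T$ and $L_\e(T_\e)$ converges along a further subsequence, the spectral curve of the limit is $u(T)$.
\end{cor}
\pf By Lemma \ref{tyu}, Theorem \ref{main} applies. Take $u$ from part (ii). By the same lemma and part (iii), the traces of the powers of the limit matrix agree with $p_n(u(T))$ on a disc. Hence they agree everywhere. \qed

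\noindent{\it Remark.} The curve $u_\e(T)$ is defined for all $T$, including the poles of the solution of (\ref{lax}). By (\ref{simp}), the Lax matrices in the harmonic gauge are uniformly bounded on compact subsets of $S^0$. If $D=0$, then bounded gauges in the sense of (iii) also exist at every $T$. One takes the harmonic metric with $R=1$ and uses Lemma \ref{comp}, Corollary \ref{gron} and (\ref{simp}).

\medskip
A connection that is merely continuous need not have horizontal sections over a base of dimension greater than one. For $W$ they are supplied by the isomonodromy equations.

\begin{cor}
Let $D=0$ and let the genus be at least two. Then through every point of $\SP$ there passes a horizontal section defined on all of $B$.
\end{cor}
\pf Every $u_0\in\SP_{T_0}$ is the spectral curve of a stable Higgs bundle $(E,\Phi)$ of degree zero, given by Hitchin's section \cite{Hit}. Solve Hitchin's equations for $R\Phi$. The connection $d_A+R\Phi+R\Phi^*$ is flat and irreducible. For $c=1/2$ and $\e=1/(2R)$ its harmonic spectral curve is $u_0$. Deform it isomonodromically and let $R\to\infty$. Corollary \ref{gron} and Theorem \ref{unif} apply as in the proof of Theorem \ref{main}. \qed

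Where the spectral curves are smooth and have distinct leading terms at the punctures, the solution of the Poisson equation in Lemma \ref{kappa} depends smoothly on $u$. There $W$ is smooth, so the limit is determined by the initial curve for as long as it stays in that set. At singular curves this is no longer true.

\medskip
\noindent{\it Example.} Let $\Gamma$ be the Riemann sphere with coordinate $x$, and let $D=4\cdot\infty$. The time $T$ enters through the local coordinate defined by $w^{-3}=x^3+\frac32Tx$. Consider the systems $\e\p_x\Psi=A_i\Psi$ on the trivial bundle, where
\[
A_1=\begin{pmatrix}x^2+T/2&0\\0&-x^2-T/2\end{pmatrix},\qquad
A_2=\begin{pmatrix}x^2&x\\Tx-\e&-x^2\end{pmatrix}.
\]
The first system is polystable, and in the coordinate $w$ it does not depend on $T$. The second is the Jimbo--Miwa system \cite{JM} for the zero solution of the second Painlev\'e equation. It is stable, since it has no constant invariant line. One checks that
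\[
\e\p_TA_2-\e\p_xQ+[A_2,Q]=0,\qquad Q=\frac12\begin{pmatrix}x&1\\T&-x\end{pmatrix}.
\]
At fixed $w$ the matrix $Q$ is replaced by $Q-xA_2/(2x^2+T)$, which is holomorphic at infinity. So the second family is isomonodromic as well.

Both families converge as $\e\to0$. By Corollary \ref{corlax}, the limit curves
\[
k^2=(x^2+T/2)^2dx^2\qquad\text{and}\qquad k^2=(x^4+Tx^2)\,dx^2
\]
are horizontal sections. They are singular for every $T$. They coincide at $T=0$ and differ for $T\neq0$. Hence $W$ is not locally Lipschitz. Alternating between the two families gives bounded initial data whose spectral curves converge at $T=0$ and at no other $T$. So the passage to a subsequence in Theorem \ref{main} cannot be removed.

\end{document}
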